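\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[skip=8pt plus1pt, indent=20pt]{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\PG}{{\rm PG}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\su}[1]{\langle #1\rangle}
\newcommand{\G}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

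\title{Parallelisms of $k$-subspaces over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\section*{Abstract}
\end{center}
A $k$-parallelism of $\F_q^n$ is a partition of the $k$-dimensional subspaces into spreads. Several infinite families are known for $k=2$, but for $k\ge3$ the literature contains only one set of parameters. We show that there is an absolute constant $A$ such that a $k$-parallelism of $\F_q^n$ exists for every $k\ge 3$, every prime power $q$ and every multiple $n\ge Ak^5$ of $k$. Thus, for each such $k$, the $q$-analog of Baranyai's theorem holds over all finite fields at once, with at most finitely many exceptional dimensions. We also show that any family of partial spreads of a $d$-dimensional subspace, no two with a common member, extends to a $k$-parallelism in a dimension that is linear in $d$.

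\noindent
\textbf{Keywords:} Parallelisms, Spreads, Baranyai's theorem, Subspace trades\\
\textbf{MSC (2020):} 51E23, 51E14, 05B25

\section{Introduction}

Let $q$ be a prime power and let $1<k<n$. All dimensions in this paper are vector space dimensions. The $1$-dimensional subspaces of $\F_q^n$ are the \textit{points} of $\PG(n-1,q)$, and we call the $k$-dimensional subspaces \textit{blocks}. Two subspaces are \textit{disjoint} if they have no point in common. A \textit{partial spread} is a set of pairwise disjoint blocks, and it is a \textit{spread} if it covers every point. A \textit{$k$-parallelism} is a partition of the set of all blocks into spreads.

Spreads exist precisely when $k$ divides $n$. For the $k$-subsets of an $n$-set, Baranyai \cite{Baranyai} proved that this divisibility condition already guarantees a parallelism. The basic problem in the area is to decide whether the same is true in $\F_q^n$ for every $q$. We first summarize what is known, treating $k=2$ and $k\geq 3$ separately.

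\subsection{Line-parallelisms}

For $q=2$, line-parallelisms exist for every even $n$. They were obtained from partitions of the Hamming code into Preparata codes by Zaitsev, Zinoviev and Semakov \cite{ZZS} and by Baker \cite{Baker}. Heering and Taranchuk \cite{HT} extended this to every Preparata-like code inside the linear Hamming code, and described the parallelisms that come from crooked functions. For arbitrary $q$, Denniston \cite{Denniston} settled $n=4$, and Beutelspacher \cite{Beutelspacher} settled all powers of two. Xu and Feng \cite{XF} treated all even $n$ for $q\in\{3,4,8,16\}$. The survey in \cite{HT} shows that the main difficulty has been to find constructions which work for every field.

\subsection{Parallelisms with $k\ge3$}

To our knowledge, the only published parameters with $k\geq3$ are $(q,k,n)=(2,3,6)$, due to Sarmiento \cite{Sarmiento}. Etzion \cite[Research problem 90]{EtzionProblems} asked for an infinite family, and the question is also discussed in the recent survey of Cameron \cite[Section 9]{Cameron}. A $k$-parallelism has $\G{n-1}{k-1}{q}$ spreads. Etzion \cite{Etzion} constructed some spreads without common blocks, and Zhang and Zhou \cite{ZZ} obtained a fraction $(q^k-1)/(q^n-1)$ of the required number.

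Keevash, Sah and Sawhney \cite{KSS} proved that subspace designs exist for all admissible $n\ge n_0(q,k)$, and they proposed Baranyai-type partitions as a further problem. In that setting the field is fixed first and the dimension is large in terms of it, so no single dimension is reached for infinitely many fields. The threshold in our main result does not involve $q$, and it is polynomial in $k$.

\begin{thm}\label{T:main}
There is an absolute constant $A$ with the following property. Let $k\ge3$, let $q$ be any prime power and let $n\ge Ak^5$. Then $\F_q^n$ has a $k$-parallelism if and only if $k$ divides $n$.
\end{thm}

For example, there is one dimension $n$ such that the planes of $\PG(n-1,q)$ can be partitioned into spreads for every $q$. Theorem \ref{T:main} follows from the case $d=t=0$ of an extension theorem.

\begin{thm}\label{T:ext}
There is an absolute constant $A$ with the following property. Let $k\ge3$, let $q$ be any prime power and let $n\ge Ak^2(d+k^3)$ be a multiple of $k$. Let $\cA_1,\dots,\cA_t$ be nonempty partial spreads in a $d$-dimensional subspace of $\F_q^n$, no two of which have a block in common. Then there is a $k$-parallelism of $\F_q^n$ in which $\cA_1,\dots,\cA_t$ lie in $t$ distinct spreads.
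\end{thm}

Two parallelisms are \textit{equivalent} if a collineation maps one onto the other. The construction produces doubly exponentially many classes.

\begin{cor}\label{C:count}
For $k\ge3$ and every multiple $n\ge Ak^5$ of $k$, there are at least $2^{q^{kn-O(k^4)}}$ inequivalent $k$-parallelisms of $\F_q^n$.
\end{cor}

Here and below, the constants implied by $O(\cdot)$ are absolute.

\subsection{On the method}

We write $\F_q^n=E\oplus U$, where $E$ is a vector space over $\F_{q^{2k}}$ and $U$ is small. Each spread is assigned a small subspace $C$ of $E$, its center. Outside $C\oplus U$, the spread is built separately in each subspace of $E$ that has $C$ as a hyperplane. Two such spreads can then exchange blocks inside a small region, which lets us move a chosen block into a chosen spread. The summand $U$ provides each block of $E$ with a large multiplicity. What remains uncovered splits into many small problems, one for each center, and these are solved with the help of the exchanges.

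Several ingredients have earlier sources. Sorting subspaces by their span over an extension field goes back to Beutelspacher \cite{Beutelspacher}. Our bundles are lifted rank-metric codes, which were used for parallelisms in \cite{Etzion} and, as resolvable transversal designs, in \cite{XF}. The plan of correcting an algebraic configuration by a signed solution is due to Keevash \cite{Keevash}, and Lemma \ref{L:trades} is a version of the splitting and elimination steps of \cite{Keevash,KSS}. Unlike those papers, we use no random approximate decomposition. This is what allows $q$ to be arbitrary.

Section \ref{S:prelim} fixes notation and contains two lemmas on general position. Section \ref{S:trades} deals with trades. In Section \ref{S:construction} we construct the spreads up to a small hole in each. In Section \ref{S:completion} we fill the holes and prove the results stated above.

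\section{Preliminaries}\label{S:prelim}

Throughout, $k\ge3$ and $[m]=(q^m-1)/(q-1)$. We put
$$L=\F_{q^k}\subset K=\F_{q^{2k}},\qquad Q=|K|,\qquad V=E\oplus U,$$
where $E=K^r$, and $U$ is an $\F_q$-space whose dimension $u$ is a multiple of $k$ with $u\ge50k^3$. To avoid confusion, the dimension of a $K$-space $C$ over $K$ is called its \textit{rank} and is written $\rk C$. The letters $C,D,W,Z$ always denote $K$-spaces, and $V_C=C\oplus U$. If $\rk C\le k$, then $V_C$ has dimension at most $2u$, so it has at most $q^{2u}$ points and at most $Q^u$ blocks.

A \textit{chain} $\Psi$ is a formal integer combination of blocks, and $\|\Psi\|$ is the sum of the absolute values of its coefficients. The linear map $\partial$ sends a block to the formal sum of its points. We identify a set of blocks or of points with the sum of its elements.

\subsection{Supports, bundles and fresh vectors}

For an $\F_q$-subspace $S$ of $V$, let $\overline S$ be its projection to $E$.

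\begin{defn}
The support $\su S$ of $S$ is the $K$-span of $\overline S$. We call $S$ free modulo $C$ if $\rk(C+\su S)=\rk C+\dim S$, and free if it is free modulo $0$. A set $\cN$ of blocks is separated modulo $C$ if its blocks are free modulo $C$ and $(C+\su X)\cap(C+\su{X'})=C$ for distinct $X,X'\in\cN$.
\end{defn}

In particular, a partial spread is separated modulo $C$ if $X+X'$ is free modulo $C$ for all of its blocks $X,X'$.

Let $B$ be a block contained in $E$. The blocks $X$ with $\overline X=B$ are the graphs of the linear maps $\varphi:B\to U$. Identify $U$ with $\F_{q^u}$ and choose a linear injection $\varepsilon:B\to U$. The graphs of the maps $\varphi+a\varepsilon$, $a\in\F_{q^u}$, form a partial spread that covers exactly the points of $B\oplus U$ outside $U$. We call it a \textit{bundle} over $B$. Every bundle belongs to a partition of the blocks over $B$ into
$$\lambda=q^{u(k-1)}$$
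bundles. To \textit{lift} a partial spread of $E$ is to replace each of its blocks by a bundle over it.

We will often enlarge a $K$-space $E_0$ to $E_0\oplus K^m$. The $m$ new basis vectors are called \textit{fresh}, and all the notions above make sense in the larger space. Let $S$ be an $\F_q$-subspace of $V_{E_0}\oplus\F_q^m$ and let $S_0=S\cap V_{E_0}$. A basis of $S$ modulo $S_0$ has $K$-independent components in $K^m$. Hence, for $C\subseteq E_0$,
\begin{equation}\label{E:fresh}
\su S\cap E_0=\su{S_0},\quad\text{and $S$ is free modulo $C$ if $S_0$ is.}
\end{equation}

\subsection{General position}

The first lemma lets us fit many fresh vectors into a space of small rank.

\begin{lem}\label{L:compress}
Given $M\geq1$ subspaces of rank at most $\rho$ in a finite $K$-space $F$, there is a $K$-linear map $\pi$ from $F$ to a space of rank at most $\rho+\log_QM$ which is injective on each of them.
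\end{lem}

\begin{proof}
Let $N$ be a maximal $K$-subspace that meets each given subspace $S$ trivially. If a vector $v$ were in none of the spaces $N+S$, then $N+Kv$ would have the same property. So the images of the given subspaces cover $F/N$, and $|F/N|\le MQ^\rho$.
\end{proof}

For subspaces $S$ of $E_0\oplus F$, we apply the lemma to their projections to $F$. The map which is the identity on $V_{E_0}$ and equals $\pi$ on $F$ is then injective on each $V_{E_0+S}$.

\begin{lem}\label{L:place}
Let $k\le h\le r$.
\begin{enumerate}
\item One can choose, for each $W\subseteq E$ of rank $k$, a subspace $Z_W\supseteq W$ of rank $h$ such that every subspace of rank $k$ lies in $Z_W$ for at most $8Q^{2hk}$ choices of $W$.
\item If $r\ge2hk+3k$, one can choose, for each $C\subseteq E$ of rank at most $k-1$, a subspace $Z_C\supseteq C$ of rank $h$ such that $\rk(Z_C\cap Z_{C'})\le\max(\rk C,\rk C')$ whenever $C\ne C'$.
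\end{enumerate}
\end{lem}

\begin{proof}
Choose all the extensions independently and uniformly at random. Let $j,s\le k$ and let $S$ have rank $s$. By symmetry and double counting, the expected number of subspaces of rank $j$ whose extension contains $S$ is $\G rjQ\G hsQ/\G rsQ$. So the expected number of them whose extension meets a given space of rank $h$ in rank at least $s$ is at most
\begin{equation}\label{E:expect}
Q^{2hk}\,\G rjQ\Big/\G rsQ .
\end{equation}

For part 1, also give each $W$ one of $8Q^{2hk}$ labels at random. Call a pair $W\ne W'$ bad if the labels agree and $\rk(Z_W\cap Z_{W'})\ge k$. By \eqref{E:expect}, the probabilities of being bad sum to at most $1/8$ over the pairs containing a given $W$.

For part 2, call a pair bad if it violates the stated inequality. Now $j<s$ in \eqref{E:expect}, so the quotient of Gaussian coefficients is at most $Q^{2k-r}$. The corresponding sum is at most $kQ^{2hk+2k-r}\le1/8$.

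In both cases each bad event is mutually independent of the events for pairs disjoint from its own, and the remaining events, itself included, have total probability at most $1/4$. The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with weights equal to twice the probabilities, gives a choice without bad pairs. Such a choice has the required property.
\end{proof}

\section{Trades}\label{S:trades}

A \textit{trade} is a pair $(\cP,\cN)$ of partial spreads with $\partial\cP=\partial\cN$. The basic example is the Segre variety of rank one tensors in $\F_q^k\otimes\F_q^k$, with its two rulings $\{x\otimes\F_q^k\}$ and $\{\F_q^k\otimes y\}$. Each ruling has $[k]$ blocks. Two blocks $Y=x\otimes\F_q^k$ and $Y'=\F_q^k\otimes y$ meet in exactly one point. Moreover, $Y+Y'$ is the kernel of the map to $(\F_q^k/\F_qx)\otimes(\F_q^k/\F_qy)$, so it meets the variety only in $Y\cup Y'$.

\begin{lem}\label{L:trades}
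Let $E_0$ be a $K$-space and let $\Psi$ be a chain in $V^0=V_{E_0}$ such that $G=\partial\Psi$ is a set of points, possibly empty. After adjoining some number $m$ of fresh vectors, we can write
$$\Psi=(\cP_0-\cN_0)+\sum_{i\ge1}(\cP_i-\cN_i),$$
where all $\cP_i,\cN_i$ are partial spreads in $V^0\oplus\F_q^m$, of total size at most $q^{3k}\|\Psi\|$, and $(\cP_i,\cN_i)$ is a trade for $i\geq1$. Call a block new if it is not contained in $V^0$. Then the following hold.
\begin{enumerate}
\item Each new block on the right occurs exactly twice, once with each sign. The other terms are those of $\Psi$, without cancellation, and they do not occur in $\cP_0$ or $\cN_0$.
\item A new block meets $V^0$ in at most one point. For a block of $\cP_0$ such a point lies in $G$, and the blocks of $\cN_0$ are disjoint from $V^0$.
\item Suppose that all blocks of $\Psi$ are free modulo some $C\subseteq E_0$. Then so are all new blocks, every $\cN_i$ with $i\geq0$ is separated modulo $C$, and the supports of two distinct new blocks meet in rank at most $1$.
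\end{enumerate}
If $\Psi$ is a chain in $E_0$, then all these blocks lie in $E_0\oplus K^m$.
\end{lem}

\begin{proof}
Write $\Psi$ as a sum of $\|\Psi\|$ terms $\pm X$. For each term, take a Segre variety whose span is the direct sum of $X$ and an $\F_q$-span of fresh vectors, with rulings $\Upsilon\ni X$ and $\Upsilon'$. We say that it is of the first kind. Split off $\pm(\Upsilon-\Upsilon')$ from $\Psi$. This replaces $\pm X$ by $\pm\Upsilon'\mp(\Upsilon\setminus\{X\})$. The blocks of $\Upsilon\setminus\{X\}$ are disjoint from $V^0$. For each point $p$ of $X$, one block of $\Upsilon'$ meets $V^0$ exactly in $p$.

At a point $p$ of $V^0$, the number of positive blocks minus the number of negative blocks is now $1$ if $p\in G$, and $0$ otherwise. Pair each negative block $Y'$ through $p$ with a different positive block $Y$ through $p$. They come from different varieties, so
$$Y\cap Y'=(Y+Y')\cap V^0=p.$$
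Take a Segre variety of the second kind, whose span is the direct sum of $Y+Y'$ and an $\F_q$-span of fresh vectors, with rulings $\Upsilon\ni Y$ and $\Upsilon'\ni Y'$. Split off $\Upsilon-\Upsilon'$. This cancels $Y$ and $Y'$. Each other block of this variety meets the previously existing space in a single point, which lies in $(Y\cup Y')\setminus\{p\}$.

Let $\cP_0-\cN_0$ be what is left after all pairs have been treated. A point of $V^0$ lies on one positive block if it is in $G$, and on no block otherwise. Any other point of one of the varieties lies on exactly two remaining blocks. Indeed, it lay on two blocks when it was created, and a cancelled block through it was replaced by exactly one block through it. These two blocks have opposite signs, as $\partial(\cP_0-\cN_0)=G$. So $\cP_0$ and $\cN_0$ are partial spreads, and parts 1 and 2 hold, as does the last sentence of the lemma. We used at most $(1+[k]/2)\|\Psi\|$ varieties with $2[k]$ blocks each, which gives the bound on the size.

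For part 3, the span of each variety meets $V^0$ inside a block of $\Psi$. By \eqref{E:fresh} it is free modulo $C$. Hence all new blocks are free modulo $C$, and $\cN_i$ is separated modulo $C$ for $i\ge1$. It also follows that the supports of two blocks of one variety meet in rank at most $1$. For new blocks created in different varieties, the same bound follows by applying \eqref{E:fresh} to the later one.

Finally, let $X,X'\in\cN_0$. It suffices to show that $(X+X')\cap V^0$ lies in a block of $\Psi$, and we may assume that $X$ and $X'$ were created in different varieties. Let $V^1$ be the sum of $V^0$ and the spans of all varieties of the first kind. As different varieties use different fresh vectors,
$$(X+X')\cap V^1=(X\cap V^1)+(X'\cap V^1).$$
Each of the two summands is disjoint from $V^0$ and lies in a variety of the first kind. If these varieties differ, the sum is disjoint from $V^0$. If they agree, the sum meets $V^0$ inside a block of $\Psi$.
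\end{proof}

\section{The construction}\label{S:construction}

\subsection{Colors and standard covers}

Fix a point $\infty$ of $U$. We use the blocks through $\infty$ as labels for the spreads and call them \textit{colors}. The \textit{center} of a color $c$ is $C_c=\su c$, which has rank at most $k-1$. Let $\iota_j$ be the number of colors with a given center of rank $j$, let $s_j$ be the number of $(k-1)$-tuples of vectors that span $K^j$, and put
$$\omega=\frac{|\GL_k(q)|}{q^k-1}=q^{k-1}|\GL_{k-1}(q)|\le q^{k^2}.$$
Counting ordered bases of $c/\infty$ gives
\begin{equation}\label{E:iota}
\iota_j\le\frac{s_j\,q^{(u-1)(k-1)}}{|\GL_{k-1}(q)|}=\frac{s_j\lambda}{\omega},\qquad\text{with equality for } j=k-1.
\end{equation}

\begin{lem}\label{L:count}
Let $W\subseteq E$ and let $p$ be a point of $V_W$. The number of blocks through $p$ with support $W$ equals the number of colors $c$ with $C_c+\su p=W$.
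\end{lem}

\begin{proof}
Sum both quantities over all $W'$ with $\su p\subseteq W'\subseteq W$. The sums count the blocks of $V_W$ through $p$ and through $\infty$ respectively, so they are equal. The claim follows by induction on $\rk W$.
\end{proof}

A \textit{flag} is a pair $(C,W)$ with $C\subset W$ and $\rk W=\rk C+1\le k$. Its \textit{sheet} is the set of points of $W$ outside $C$. The sheets belonging to a fixed $C$ partition the points of $E$ outside $C$. We call $C$, and every flag $(C,W)$, \textit{top} if $\rk C=k-1$ and \textit{low} if $\rk C<k-1$.

\begin{defn}
Let $(C,W)$ be a flag and let $e\in W\setminus C$. For each tuple $(a_1,\dots,a_{k-1})$ that spans $C$, the blocks
\begin{equation}\label{E:standard}
\Big\{x(e+v)+\sum_{i=1}^{k-1}x^{q^i}a_i\ :\ x\in\beta L\Big\},\qquad v\in C,\quad\beta\in K^*/L^*,
\end{equation}
form a standard cover of the flag.
\end{defn}

Another choice of $e$ only permutes the standard covers.

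\begin{lem}\label{L:covers}
\begin{enumerate}
\item A flag $(C,W)$ with $\rk C=j$ has $s_j$ standard covers, no two of which have a block in common. Each partitions the sheet into blocks with support $W$.
\item A block $B\subseteq E$ lies in a standard cover of exactly $\omega$ flags if it is free, and of at most $\omega-1$ flags otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
A nonzero $K$-combination of $x,x^q,\dots,x^{q^{k-1}}$ has at most $q^{k-1}$ roots. So these functions are a $K$-basis of the $\F_q$-linear maps $\beta L\to K$. It follows that each block of $W$ whose image in $W/C$ is a one-dimensional $L$-subspace has the form \eqref{E:standard} for unique $\beta L$ and $v,a_1,\dots,a_{k-1}\in C$. Its support is spanned by $e+v$ and the $a_i$. For fixed $a_i$, a vector $xe+w$ with $x\neq0$ and $w\in C$ determines $\beta L$ and $v$. This proves part 1.

Let $W=\su B$. The flags in part 2 are the pairs $(\ker f,W)$, where $f$ is a $K$-linear form on $W$ with $f(B)=L$. Each of them arises from $q^k-1$ forms. Such a form is determined by its restriction to $B$, which is one of the $|\GL_k(q)|$ isomorphisms $B\to L$. These isomorphisms span the $K$-space of all $\F_q$-linear maps $B\to K$, as one sees by composing one of them with the maps $x\mapsto x^{q^i}$. So all of them extend to $K$-linear forms on $W$ if and only if $\rk W=k$.
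\end{proof}

For each flag $(C,W)$ with $\rk C=j$, fix a \textit{list} of $\iota_j$ standard covers in which the multiplicities of any two standard covers differ by at most one. Let $\mu(B)$ be the total number of occurrences of a block $B\subseteq E$ in all lists. Since $\lambda\geq\omega^2$, equation \eqref{E:iota} and Lemma \ref{L:covers} give
\begin{equation}\label{E:mult}
|\mu(B)-\lambda|\le\omega\ \text{ if $B$ is free},\qquad
\mu(B)\le(\omega-1)\Big(\frac\lambda\omega+1\Big)\le\lambda\ \text{ otherwise}.
\end{equation}

\subsection{The blocks that are not free}

For each low flag $(C,W)$, give one entry of its list to each color with center $C$. Lift all these covers in such a way that no block of $V$ is used twice, which is possible by \eqref{E:mult}. These choices stay fixed from now on. No block used so far meets $U$.

\begin{lem}\label{L:U}
Let $C$ be top. The blocks with support $C$ that meet $U$ can be partitioned into partial spreads $\cU_c$, one for each color $c$ with center $C$, each of which covers $U$.
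\end{lem}

\begin{proof}
Write $\iota=\iota_{k-1}$. Each of these blocks has one point in $U$ and $b=[k]-1$ further points. By Lemma \ref{L:count}, each point $z$ of $U$ lies on $\iota$ of them. The maps $(x,y)\mapsto(gx,y+\varphi(x))$ of $C\oplus U$, with $g$ invertible and $K$-linear and $\varphi$ linear over $\F_q$, fix $U$ pointwise and permute the blocks. They are transitive on the $N=q^u[2k(k-1)]$ points of $V_C$ outside $U$. So each of these points lies on $b\iota/N$ of the blocks through $z$.

We treat the points $z$ one at a time, and match the blocks through $z$ with the colors. A block may be given to a color if it is disjoint from the blocks which that color already has. Each block excludes at most $b^2[u]\iota/N$ colors, and each color excludes at most that many blocks. As $k\geq 3$, we have $b^2[u]/N\le q^{2k}/[2k(k-1)]\le1/2$. So the admissible pairs form a bipartite graph with parts of size $\iota$ and minimum degree at least $\iota/2$. It has a perfect matching by Hall's theorem.
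\end{proof}

Fix such partitions, and put $\cU_c=\emptyset$ if $C_c$ is low. The \textit{hole} $H_c$ is the set of points of $V_{C_c}$ that $\cU_c$ does not cover. For $\rk C\le k-1$, let $\cL_C$ be the set of blocks with support $C$ that lie neither in one of the lifted covers nor in some $\cU_c$.

Let $p$ be a point of $V_C$. Each color $c$ with $C_c\ne C$ and $C_c+\su p=C$ has exactly one block through $p$ in its lifted cover of $(C_c,C)$. Lemma \ref{L:count} therefore gives
\begin{equation}\label{E:leftover}
\partial\cL_C=\sum_{c\,:\,C_c=C}H_c .
\end{equation}

\subsection{The free blocks}

We now correct the multiplicities of the free blocks. For later use, we allow some parts of the result to be prescribed.

\begin{defn}\label{D:demand}
A demand of a color $c$ is one of the following.
\begin{enumerate}
\item A reservation consists of a flag $(C_c,W)$ and a standard cover of it. If the flag is low, this must be the cover already given to $c$. The reservation uses this flag.
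\item A request consists of a block $B\subseteq E$ that is free modulo $C_c$, and a hyperplane $C_B$ of $\su B$ such that $B$ lies in a standard cover of $(C_B,\su B)$. It uses all flags $(C_c,W)$ and $(C_B,W)$ with $W\subseteq C_c+\su B$.
\end{enumerate}
A set of demands is compatible if no top flag is used by two demands, and no low flag is used by two demands of the same color.
\end{defn}

A suitable $C_B$ always exists by Lemma \ref{L:covers}.

\begin{prop}\label{P:base}
Let $r\ge6k^2$. For every compatible set of demands there are partial spreads $\cS_c$ of $E$, one for each color, with the following properties.
\begin{enumerate}
\item $\cS_c$ covers exactly the points of $E$ outside $C_c$.
\item A block $B\subseteq E$ lies in exactly $\lambda$ of the $\cS_c$ if it is free, and in exactly $\mu(B)$ of them otherwise.
\item $\cS_c$ contains all covers reserved by $c$ and all blocks requested by $c$.
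\end{enumerate}
\end{prop}

\begin{proof}
We begin with the exchange that serves a request of $c$ for $B$. Suppose that every color has a standard cover on each of its sheets. Let $c'$ be a color with center $C_B$ whose cover of $(C_B,\su B)$ contains $B$. We call $c'$ the \textit{helper}. The space $C_c+C_B$ is a hyperplane of $C_c+\su B$, and it meets $\su B$ in $C_B$. The points of $C_c+\su B$ outside this hyperplane form a union of sheets of $c$ and also a union of sheets of $c'$, and they include the points of $B$. So $c$ and $c'$ can exchange their blocks on this set, after which $B$ belongs to $c$. Only flags used by the request are affected.

Next we describe the correction. For $W$ of rank $k$, let
$$J_W=\sum_{B\subseteq E,\ \su B=W}\big(\lambda-\mu(B)\big)B.$$
For a point $p$ of $W$, the number of blocks of $V$ through $p$ with support $W$ is $\lambda$ times the number of blocks $B\supseteq p$ in this sum. The number of colors with $C_c+\su p=W$ is the sum of $\mu(B)$ over the same blocks. So $\partial J_W=0$ by Lemma \ref{L:count}.

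By \eqref{E:mult} we have $\|J_W\|\le\omega Q^{k^2}$. Lemma \ref{L:trades}, with $E_0=W$ and $G=\emptyset$, writes $J_W=\sum_i(\cP_i-\cN_i)$, where each pair is a trade of free blocks, with at most $T=Q^{2k^2}$ blocks in total. Let $D_W$ be the $K$-span of $k-1$ further fresh vectors. Then each $\cN_i$ is separated modulo $D_W$. Apply Lemma \ref{L:compress} to the spaces $D_W+\su B+\su{B'}$, where $B,B'$ are blocks of these trades. It shows that the whole configuration can be realized in any space of rank $6k^2\ge k+3k+\log_QT^2$ that contains $W$. We realize it in the space $Z_W$ given by part 1 of Lemma \ref{L:place} with $h=6k^2$.

Each trade will be carried out in a color with center $D_W$, which requests all blocks of $\cN_i$. These requests use different flags $(D_W,W')$, since $\cN_i$ is separated. Say that a color is \textit{engaged} on one of its flags if that flag is used by one of its own demands, or by a request for which it is the helper. We must choose the colors so that none is engaged twice on the same flag.

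First choose any helpers for the given requests. By compatibility, no color is engaged twice on a flag, and at most one color is engaged on each top flag. Then choose the colors and the helpers for the trades one at a time. Each $W$ needs at most $2T$ colors, and each of them is engaged on at most $Q^{6k^2}$ flags, all inside $Z_W$. By Lemma \ref{L:place}, the number of colors engaged on a top flag never exceeds $\Delta=1+16TQ^{12k^3}$. So each choice has to avoid at most
\begin{equation}\label{E:room}
Q^{6k^2}\Delta\le Q^{15k^3}<\lfloor\lambda/\omega\rfloor
\end{equation}
colors, where we used $u\ge50k^3$. There are $\iota_{k-1}\ge\lambda/\omega$ colors with each top center, so the choices can be made.

Now distribute the list of each top flag among the colors with that center. Reservations and helpers prescribe the covers of at most $\Delta$ colors. Every standard cover occurs at least $\lfloor\lambda/\omega\rfloor>\Delta$ times in the list, so all prescriptions can be met. Carry out all exchanges, which do not interfere with each other. Finally, replace each $\cN_i$ by $\cP_i$ in its color. This changes only sheets on which the color was engaged for that trade, and it adds $\sum_WJ_W$ to the multiplicities. The result has the three properties.
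\end{proof}

\noindent\textbf{Remark}: The exchanges may move the cover of a low flag to another color. When we lift the $\cS_c$, such a cover keeps the lift that was fixed for it.

\section{Filling the holes}\label{S:completion}

Lifting the $\cS_c$ and adding the $\cU_c$ gives partial spreads that miss only the holes $H_c$, and that use every block outside the sets $\cL_C$ exactly once. We repair this separately for each $C$. Throughout the section, $\cA_1,\dots,\cA_t$ are nonempty partial spreads in $U$ without common blocks. Note that $\cL_0$ is the set of all blocks in $U$.

\begin{prop}\label{P:repair}
There is an absolute constant $A_1$ such that the following holds. Let $C\subseteq Z\subseteq E$, where $\rk C\le k-1$ and $\rk Z\ge A_1u$. Then there is a set of colors, consisting of all colors with center $C$ and some colors with top centers in $Z$, and for each of them there are sets $\cI_c$ and $\cR_c$ of blocks of $V_Z$, with these properties.
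\begin{enumerate}
\item $\partial\cI_c-\partial\cR_c$ equals $H_c$ if $C_c=C$, and $0$ otherwise.
\item $\sum_c(\cI_c-\cR_c)=\cL_C$.
\item There is a compatible set of demands, using only flags inside $Z$, such that $\cR_c$ consists of a lift of each cover reserved by $c$ (the fixed lift if the flag is low), one block over each block requested by $c$, and, only if $C$ is low, some blocks of $\cU_c$. No subspace of rank $k$ is the support of blocks from two different demands.
\item If $C=0$, then $\cA_1,\dots,\cA_t$ lie in the sets $\cI_c$ of $t$ distinct colors.
\end{enumerate}
\end{prop}

The blocks of $\cR_c$ will be removed from color $c$, and those of $\cI_c$ will be inserted.

\begin{proof}
By Lemma \ref{L:compress}, there is a space $Z'$ of rank $O(u)$ with $C\subseteq Z'\subseteq Z$ that contains $Q^{3u}$ subspaces of rank $k-1$, any four of which are independent modulo $C$. We call them \textit{auxiliary}, and we use each at most once.

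\textit{Step 1: prescribing blocks.} A \textit{task} is a triple $(c,\Omega,\cX)$. Here $c$ is a color, $\Omega$ is a set of points of $V_{C_c}$, and $\cX$ is a partial spread whose points in $V_{C_c}$ are exactly the points of $\Omega$ in $U$. The aim is to insert $\cX$ into color $c$ and to cover $\Omega$.

\underline{Case 1:} $C$ is top.\\
Take the task $(c,H_c,\emptyset)$ for each color $c$ with center $C$. In this case no block of $\cL_C$ meets $U$.

\underline{Case 2:} $C$ is low, of rank $j$.\\
Partition the blocks of $\cL_C$ that meet $U$ into partial spreads $\cA$. We take single blocks as parts, except that $\cA_1,\dots,\cA_t$ are parts when $C=0$. For each part $\cA$, choose a color $c_\cA$ with an auxiliary center. Let $\cY_\cA$ consist of the blocks of $\cU_{c_\cA}$ whose point in $U$ is covered by $\cA$. Take the task $(c_\cA,\partial\cY_\cA,\cA)$.

By \eqref{E:leftover}, each point $z$ of $U$ is covered by exactly $\iota_j$ parts. So it lies on exactly $\iota_j$ blocks of $\bigcup_\cA\cY_\cA$. Give one of these blocks to each color with center $C$. After this has been done for all $z$, such a color $c$ has a set $\cX_c$ of blocks that covers $U$. It is a partial spread, because each $\cY_\cA$ is one and the auxiliary centers are pairwise disjoint. Its blocks meet $V_C$ only in $U$. Take the task $(c,H_c,\cX_c)$.

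In both cases, for each task and each point $p\in\Omega$ outside $U$, let a \textit{filler} be the block spanned over $\F_q$ by $p$ and a $K$-basis of an unused auxiliary space. There are at most $2Q^u$ tasks with at most $q^{2u}$ fillers each, so the auxiliary spaces suffice. Fillers are free. If $\cF$ is the set of fillers of a task, then $\cX\cup\cF$ is a partial spread whose set of points in $V_{C_c}$ is exactly $\Omega$.

\textit{Step 2: making room.} For each task, reserve every flag $(C_c,W)$ such that $\cX\cup\cF$ covers a point of $V_W$ outside $V_{C_c}$. On a low flag take the fixed lifted cover of $c$. On a top flag take any lift of any standard cover. Let $\cB$ be the union of these lifted covers. Then
$$G=\Omega+\partial\cB-\partial\cX-\partial\cF$$
is a set of points outside $V_{C_c}$.

From now on we enlarge $Z'$ by fresh vectors. A \textit{fresh center} is the $K$-span of $k-1$ fresh vectors. In Step 5 it will become a subspace of $Z$, and we may then pick any color with that center.

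The blocks of $\cL_C$ that are disjoint from $U$ still need a color, and so do the blocks of the sets $\cB$ that come from low flags. For each such block $X$, take a color $c$ with a fresh center and the task $(c,\emptyset,\{X\})$. It has no fillers, and we define its reservations, $\cB$ and $G$ as above. All its flags are top, so no further tasks arise.

\textit{Step 3: covering the remaining points.} We treat the tasks one at a time. Since $k$ divides $\dim V_C$, the space $V_C$ has a spread. So each $\Omega$ is the boundary of a chain, and $G=\partial\Psi$ with $\|\Psi\|\le Q^{O(u)}$. Apply Lemma \ref{L:trades} to $\Psi$, with $E_0$ the whole $K$-space constructed so far, and keep only $\Psi'=\cP_0-\cN_0$. Then $\partial\Psi'=G$. As $G$ misses $V_{C_c}$, part 2 of that lemma and \eqref{E:fresh} show that the blocks of $\Psi'$ are free modulo $C_c$.

Apply the lemma again, to $\Psi'$ in the enlarged space, and call the resulting pair of index $0$ simply $\cP,\cN$. Then $\partial\cP=G+\partial\cN$, and $\cN$ is separated modulo $C_c$. Let $c$ request $\overline X$ for each $X\in\cN$, and put
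$$\cI_c=\cX+\cF+\cP,\qquad\cR_c=\cB+\cN+\cY,$$
where $\cY=\cY_\cA$ if $c=c_\cA$, and $\cY$ is empty otherwise. Then $\partial\cI_c-\partial\cR_c=\Omega-\partial\cY$, which is property 1. Property 4 holds by construction.

\textit{Step 4: balancing the blocks.} Let $J=\cL_C-\sum(\cI_c-\cR_c)$, where the sum is over all tasks. By \eqref{E:leftover} and property 1, we have $\partial J=0$. The blocks of $\cL_C$, those of the sets $\cY_\cA$, and those removed from low flags were each inserted exactly once. So they cancel in $J$. The positive terms of $J$ are the blocks removed from top flags and the blocks of the sets $\cN$. Its negative terms are the fillers and the blocks of the sets $\cP$. All of these are free.

By Lemma \ref{L:trades}, we can write $J=\sum_{i\geq0}(\cP_i-\cN_i)$, where each pair is a trade and each $\cN_i$ is separated modulo $0$. For each $i$, take a color $c$ with a fresh center. Then $\cN_i$ is separated modulo $C_c$. Put $\cI_c=\cP_i$ and $\cR_c=\cN_i$, and let $c$ request $\overline X$ for each $X\in\cN_i$. Now properties 1 and 2 hold.

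\textit{Step 5: checking the demands.} Call a block \textit{special} if it is a filler, a block of one of the sets $\cP$ or $\cN$ of Step 3, or a new block of Step 4. We claim:
\begin{quote}
$(\ast)$ The support of a special block meets the support of any other special block, and the center of any color used above, in rank at most $1$.
\end{quote}
For fillers and centers in $Z'$, this follows from the independence of any four auxiliary spaces modulo $C$. For two blocks from the same application of Lemma \ref{L:trades}, it is part 3 of that lemma. In every other case, the later of the two objects is either a fresh center or a block that meets the earlier space in at most one point, and \eqref{E:fresh} applies.

Every request is for the projection of a special block. No special block is requested twice, by part 1 of Lemma \ref{L:trades} and because the blocks requested in Step 3 are positive terms of $J$. Since $k-1\ge2$, the claim $(\ast)$ shows that the spaces $C_B$ of the requests differ from each other and from all the centers used. So it remains to compare flags of the form $(C_c,W)$.

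The requests of one color use different flags, by separation. The support of a block requested in Step 3 is disjoint from the $K$-space that existed before it was created. That space contains all reserved flags and all flags used by earlier tasks, so the request uses none of these. Apart from the colors with center $C$, all our colors have distinct centers. If $C$ is top, two colors with center $C$ reserve different flags, since their fillers use different auxiliary spaces. Hence the demands are compatible.

Two distinct top centers used above are disjoint. As $2k-2>k$, no space $W$ of rank $k$ occurs in two reservations. By $(\ast)$, such a space $W$ is not the support of a requested block, and requested blocks have distinct supports. This gives property 3.

It remains to move the configuration into $Z$. Each of the four steps multiplies the number of objects by at most $Q^{O(u)}$, so there are $Q^{O(u)}$ centers and supports of blocks in total. Apply Lemma \ref{L:compress} to all sums of at most four of them. If $A_1$ is large enough, this maps the fresh vectors into a complement of $Z'$ in $Z$. The resulting map fixes $V_{Z'}$ and is injective on $V_{Z'+S}$ for each such sum $S$. So it preserves the chain identities and all the conditions on ranks and intersections checked above.
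\end{proof}

We can now prove the extension theorem, which we restate.

\noindent
\textbf{Theorem \ref{T:ext}.} \emph{There is an absolute constant $A$ with the following property. Let $k\ge3$, let $q$ be any prime power and let $n\ge Ak^2(d+k^3)$ be a multiple of $k$. Let $\cA_1,\dots,\cA_t$ be nonempty partial spreads in a $d$-dimensional subspace of $\F_q^n$, no two of which have a block in common. Then there is a $k$-parallelism of $\F_q^n$ in which $\cA_1,\dots,\cA_t$ lie in $t$ distinct spreads.}

\begin{proof}
Let $u$ be the least integer with $u\ge\max(d,50k^3)$ and $u\equiv n\pmod{2k}$. Then $k$ divides $u$. Put $r=(n-u)/(2k)$ and $h=\lceil A_1u\rceil$. If $A$ is large enough, then $r\ge2hk+3k$ and $r\geq 6k^2$. Identify $\F_q^n$ with $E\oplus U$ in such a way that $U$ contains the given subspace.

Take the spaces $Z_C$ from part 2 of Lemma \ref{L:place}, and apply Proposition \ref{P:repair} to each pair $C\subseteq Z_C$. We call the result the repair at $C$. No subspace of rank $k$ lies in two of the spaces $Z_C$. A low flag $(C,W)$ is used only by the repair at $C$. So the set of all demands of all repairs is compatible, and each free block of $E$ occurs in at most one demand. Furthermore, the spaces $Z_C$ of two low subspaces $C$ have no top center in common. So at most one repair removes blocks from any given $\cU_c$.

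Let $\cS_c$ be given by Proposition \ref{P:base} for these demands. Each free block $B$ of $E$ occurs in exactly $\lambda$ of them. Partition the blocks over $B$ into $\lambda$ bundles and give one bundle to each occurrence. At most one demand concerns $B$, so we can arrange that its color receives the bundle, or the block, that is to be removed from it. The other blocks of the $\cS_c$ keep their fixed lifts.

Let $\cT_c$ be the union of $\cU_c$ and the lift of $\cS_c$. This is a partial spread that covers exactly the points outside $H_c$. Every block of $V$ occurs exactly once in
$$\sum_c\cT_c+\sum_C\cL_C .$$
For a fixed color $c$, the sets $\cR_c$ of the different repairs are pairwise disjoint subsets of $\cT_c$. Remove them and add all the sets $\cI_c$. By property 1 of Proposition \ref{P:repair}, the result is a chain with nonnegative coefficients that covers each point exactly once. So it is a spread. By property 2, each block lies in exactly one of these spreads. By property 4, the $\cA_i$ lie in distinct spreads.
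\end{proof}

\begin{proof}[Proof of Corollary \ref{C:count}]
Take $d=t=0$ above, so that $u=O(k^3)$. By \eqref{E:room}, each top flag has at least two colors that are not engaged on it. Their lifted covers of this flag are still present in the final parallelism, and we may exchange them, independently for each top flag. These exchanges move no block through $\infty$, so different choices give different parallelisms. The number of top flags is at least $Q^{k(r-k)}=q^{k(n-u)-2k^3}$. Hence there are at least $2^{q^{kn-O(k^4)}}$ parallelisms. Each equivalence class has at most $|{\rm P\Gamma L}(n,q)|\le q^{n^2+1}$ members, and dividing by this number does not change the form of the bound.
\end{proof}

\section{Concluding Remarks}

Consider the graph on the blocks in which two blocks are adjacent if they share a point. The blocks through a point form a clique, and a parallelism is a coloring with as many colors as this clique has vertices. Theorem \ref{T:main} therefore shows that the action of ${\rm P\Gamma L}(n,q)$ on $k$-subspaces is not synchronizing, for every $q$, every $k\geq 3$ and every multiple $n\ge Ak^5$ of $k$. We refer to \cite[Section 9]{Cameron} for this notion and for the case of lines.

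We have not computed the constant $A$, and we have not tried to optimize the exponent $5$. The dimensions $n<Ak^5$ are not settled here. Our exchange between two colors with top centers takes place in a space of rank $2k-1$ over $K$, so the present construction cannot reach dimensions below the order of $k^2$. The most interesting remaining case is $n=2k$, where every spread defines a translation plane of order $q^k$. Already for $k=3$ we do not know whether $\F_q^6$ has a $3$-parallelism for any $q>2$.

\end{document}
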